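\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}

\title[Generic well-posedness for compressible Euler]
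{Generic global well-posedness of the multi-dimensional compressible Euler equations and universality in their inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the isentropic Euler equations on the two- and three-dimensional torus, with finite-energy data of any size and a body force in $C_tL^q_x$, where $q<\infty$ is arbitrarily large. We prove that, on every time interval, the data and forces that produce a classical solution are dense. Consequently, for a residual set of data and forces there is exactly one global admissible weak solution. It satisfies the energy equality, depends continuously on the data, and is the vanishing viscosity limit. We also prove that, in three dimensions, a weak solution of the unforced Euler equations is a strong limit of classical solutions of the compressible Navier--Stokes equations with vanishing viscosity and vanishing forces if and only if its energy is nonincreasing. This includes every entropy solution obtained by convex integration. Both results come from a smooth construction in which a light and very fast stream of gas carries the entire Reynolds stress.
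\end{abstract}

\maketitle

\section{Introduction}

The isentropic Euler equations are the basic model for a gas whose viscosity is negligible. They are the case $\nu=0$ of the compressible Navier--Stokes system
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_t\rho+\Dv(\rho u)=0,\\
&\partial_t(\rho u)+\Dv(\rho u\otimes u)+\nabla\rho^\gamma=\nu(\Delta u+\beta\nabla\Dv u)+\rho f,
\end{aligned}
\right.
\end{equation}
where $\rho$ is the density, $u$ the velocity, $f$ a body force, and $\beta\ge0$ is fixed. We work on $\T^n=\R^n/\mathbb Z^n$ and assume throughout that
\begin{equation}\label{gamma}
n\in\{2,3\},\qquad 1<\gamma\le 1+\frac2n,
\end{equation}
which is the range of ideal gases. With $m=\rho u$ and $P(\rho)=\rho^\gamma/(\gamma-1)$, the energy and the work of the force are
\[
\cE(\rho,m):=\int_{\T^n}\frac{|m|^2}{2\rho}+P(\rho)\,dx,\qquad
\cW(t):=\int_0^t\int_{\T^n}m\cdot f\,dx\,dt'.
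\]
One would like to know that the Euler equations have a global solution which does not create energy, that this solution is unique, and that it is the limit of viscous flows as $\nu\to0$.

In one dimension a good part of this is known. The inviscid limit holds along subsequences for finite-energy data \cite{CP}, and small shocks are unique and stable in the class of inviscid limits \cite{KV}. In several dimensions, classical solutions break down \cite{Si}. They are unique among admissible solutions while they last \cite{Da,GSW}, but De Lellis--Sz\'ekelyhidi \cite{DS} showed that admissible weak solutions are not unique in general. Uniqueness fails for Riemann data \cite{CDK,MK} and, by the work of Chen--Vasseur--Yu \cite{CVY}, for a dense set of data in the energy space. The latter remains true for entropy solutions, which satisfy the energy inequality in local form \cite{CF,BM}. See \cite{Fe} for a survey of the well-posedness problem.

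Singular limits might be expected to discard the spurious solutions. Chen--Vasseur--Wang--Yu \cite{CVWY} found instead that the low Mach number limit is \emph{universal}: every incompressible weak solution is a limit of compressible ones. Buckmaster--Vicol \cite{BV} had proved a result of this type for the incompressible inviscid limit. In both papers the approximating solutions are themselves produced by convex integration, and no energy inequality is imposed on them. Whether convex integration solutions are limits of physical viscous flows is a different question; see the discussion in \cite{ChP}. The smooth incompressible examples of anomalous dissipation in \cite{BD,Ch} are particular flows, driven by forces that survive in the limit.

Here we ask which solutions of the compressible Euler equations can be approximated by \emph{classical} ones, and whether ill-posedness is typical or exceptional.

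\subsection*{A Perspective from Classical Solutions}
The two questions are linked by weak--strong stability. If classical solutions are dense, then uniqueness holds on a residual set. This is how generic well-posedness is proved for the two-dimensional incompressible Euler equations, where smooth data stay smooth; see Lions \cite{Li} and Galeati \cite{Ga}. For the three-dimensional incompressible Navier--Stokes equations, regular solutions are known to exist for a dense set of forces in suitable weak norms \cite{SvW}.

For an inviscid gas this route appears to be closed by the formation of shocks. We show that it is open in dimensions two and three. A perturbation of the data that is small in energy, together with a perturbation of the force that is small in $L^q$ uniformly in time, prevents all singularities for as long as we wish. Moreover, the resulting classical solution can be made to follow any prescribed admissible subsolution.

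\subsection*{Strategy and the Key Idea}
As in \cite{CVY,CVWY}, we first pass to a smooth subsolution with a positive definite Reynolds stress $R$. Convex integration would now remove $R$ in infinitely many steps, with errors that are small in negative norms. We need to remove it in finitely many steps, with an error that is small in $L^q$. We do so in three stages.

First, we replace $R$ by the stress of one small ring of circulating gas. The ring moves and changes its shape so quickly that its stress equals $R$ on average. Each particle moves on an ellipse whose size is proportional to its speed. Thus all particles keep the same period, however much energy they exchange with the surrounding flow.

Second, we let only a sector of the ring be occupied, by a stream of mass $O(h^2)$ and speed of order $1/h$. Each particle of the stream runs along a material line of the surrounding gas. Since the stream has a front end, these lines can be chosen as it advances. The force needed to keep it on its path is of order $h^{-2}$. Up to a prescribed drag and a bounded error, this force is orthogonal to the relative velocity.

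Third, we turn the stream and the surrounding gas into a single smooth flow by interleaving them in thin layers. A small oscillation of the pressure supplies the orthogonal force. In three dimensions, viscosity acting at a still finer scale supplies the drag. The bounded error acts on a volume $O(h^2)$, and is therefore small in every $L^q$ with $q<\infty$.

The idea of steering an ideal fluid by small forces, with the help of flows having several velocities at one point, is due to Shnirelman \cite{Sh1,Sh2}, who treated incompressible fluids. The description of fine shear layers by several phases appears in Brenier \cite{Br}. Our first stage uses relaxed controls \cite{Yo}, and our drag is a form of Taylor dispersion \cite{Ta}. The convexity behind the range \eqref{gamma} is taken from \cite{CVY}. To our knowledge, the ring, the fast stream and their realization by a smooth compressible flow are new.

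\subsection*{Main Results}
Let $\cD$ be the set of pairs $(\rho,m)$ with $\rho\ge0$, $m=0$ on $\{\rho=0\}$ and $\cE(\rho,m)<\infty$. It carries the energy distance
\[
d\big((\rho,m),(\rho',m')\big):=\|\rho-\rho'\|_{L^\gamma}+\Big\|\frac{m}{\sqrt\rho}-\frac{m'}{\sqrt{\rho'}}\Big\|_{L^2},
\]
where the quotients are zero on the vacuum. Put $q_0:=2\gamma/(\gamma-1)$. By H\"older's inequality,
\begin{equation}\label{work}
\Big|\int_{\T^n} m\cdot f\,dx\Big|\le C\big(1+\cE(\rho,m)\big)\|f\|_{L^{q_0}}.
\end{equation}
Fix any $q\in[q_0,\infty)$, and let $\cF$ be either $C([0,\infty);L^q)$ or $L^1_{\rm loc}([0,\infty);L^q)$, with the topology of convergence on bounded time intervals. A \emph{datum} is a triple $(\rho^0,m^0,f)\in\cD\times\cF$. The space $\cD\times\cF$ is separable and completely metrizable; see Section \ref{sec pf}.

\begin{Definition}\label{def weak}
A \emph{weak solution} of \eqref{NS} on $[0,T_*)$, $T_*\le\infty$, is a map $(\rho,m):[0,T_*)\to\cD$ such that
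\begin{itemize}
\item $(\rho,m)$ is weakly continuous in $L^\gamma\times L^{2\gamma/(\gamma+1)}$, and its energy $\cE(t)$ is locally bounded;
\item \eqref{NS} holds in distributions with $m=\rho u$, where $u\in L^2_{\rm loc}([0,T_*);H^1)$ if $\nu>0$.
\end{itemize}
It is \emph{admissible} if, for all $t$,
\[
\cE(t)+\nu\int_0^t\int_{\T^n}|\nabla u|^2\,dx\,dt'\le\cE(0)+\cW(t).
\]
A solution on $[0,T]$ is \emph{classical} if $\rho,u,f\in C^\infty([0,T]\times\T^n)$ and $\rho>0$.
\end{Definition}

Our first result concerns the Cauchy problem.

\begin{Theorem}\label{thm generic}
Consider the Euler equations, that is, \eqref{NS} with $\nu=0$. For every $T<\infty$, the data that have a classical solution on $[0,T]$ are dense in $\cD\times\cF$. Moreover, there is a dense $G_\delta$ set $\mathcal G\subset\cD\times\cF$ such that the following holds for every datum in $\mathcal G$.
\begin{itemize}
\item There is an admissible weak solution $(\rho,m)$ on $[0,\infty)$. Every admissible weak solution on an interval $[0,T_*)$ with the same datum coincides with it.
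\item The solution belongs to $C([0,\infty);\cD)$, and $\cE(t)=\cE(0)+\cW(t)$ for all $t$.
\item Let $(\rho_j,m_j)$ be global admissible weak solutions of \eqref{NS} with viscosities $0\le\nu_j\to0$, whose data converge to the given datum. Then $(\rho_j,m_j)\to(\rho,m)$ in $\cD$, locally uniformly in time.
\end{itemize}
\end{Theorem}

The second result determines all strong limits of classical solutions.

\begin{Theorem}\label{thm universal}
Let $(\rho,m)$ be a weak solution of the Euler equations on $[0,T_*)$ with $f=0$. If $n=3$, the following are equivalent.
\begin{itemize}
\item[(a)] The energy $\cE(t)$ is nonincreasing on a set of times of full measure containing $0$.
\item[(b)] For every $T<T_*$ and all small $\nu>0$ there are classical solutions $(\rho_\nu,u_\nu,f_\nu)$ of \eqref{NS} on $[0,T]$ such that, as $\nu\to0$,
\begin{gather*}
f_\nu\to0\quad\text{in }C([0,T];L^q)\text{ for every }q<\infty,\\
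(\rho_\nu,\rho_\nu u_\nu)(t)\to(\rho,m)(t)\quad\text{in $\cD$, for $t=0$ and for a.e. }t\in(0,T).
\end{gather*}
\end{itemize}
If $n=2$ or $3$, then $(\rho,m)$ is the limit in this sense of a sequence of classical solutions with $\nu=0$ if and only if $\cE(t)=\cE(0)$ for a.e.\ $t$.
\end{Theorem}

Every entropy solution on $\T^3$ satisfies (a). In particular, all members of the non-unique families of \cite{CF,BM} are inviscid limits, and viscosity dissipates along the approximation exactly the energy that they lose. An admissibility criterion that is stable under the limits in (b) can require no more than (a).

\begin{Remark}[On the role of the force]
Our construction needs the force. By the Kuratowski--Ulam theorem there is a residual set of forces, hence arbitrarily small ones, for each of which the three conclusions of Theorem \ref{thm generic} hold for generic initial states. We do not know whether $f=0$ is one of them, nor whether one can take $f_\nu=0$ in Theorem \ref{thm universal}. The velocities that we construct are not uniformly bounded in $L^3$, and we make no claim about the local energy inequality for generic data.
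\end{Remark}

\subsection*{Outline of the Paper}
Section \ref{sec sub} provides subsolutions for all data (Lemma \ref{lem exist}) and regularizes them (Lemma \ref{lem smooth}). Section \ref{sec real} contains the three stages of the construction (Lemmas \ref{lem ring}, \ref{lem stream} and \ref{lem layers}), which together give Proposition \ref{prop real}. Both theorems are proved in Section \ref{sec pf}.

\section{Subsolutions to the compressible Euler equations}\label{sec sub}

The material of this section is essentially known; compare \cite{BFH,CVY,CVWY}. We include the proofs because of the force.

A \emph{subsolution} on $[0,T_*)$ is a pair $(\rho,m)$ with the first property in Definition \ref{def weak}, together with positive semidefinite matrix-valued measures $R(t)$, weakly measurable and locally bounded in $t$, such that
\begin{equation}\label{sub}
\partial_t\rho+\Dv m=0,\qquad \partial_tm+\Dv\Pi=\rho f,\qquad
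\Pi:=\frac{m\otimes m}{\rho}+\rho^\gamma\id+R.
\end{equation}
Its total energy is
\begin{equation}\label{total}
\cT:=\cE(\rho,m)+\frac12\int_{\T^n}\tr R=\frac12\int_{\T^n}\tr\Pi+\Big(\frac1{\gamma-1}-\frac n2\Big)\int_{\T^n}\rho^\gamma\,dx .
\end{equation}
The subsolution is \emph{admissible} if $\cT(t)\le\cE(0)+\cW(t)$ for a.e.\ $t$. In that case $\cE(t)\le\cE(0)+\cW(t)$ for all $t$, by lower semicontinuity.

For each $\xi\in\R^n$ the function $(m\cdot\xi)^2/\rho+\rho^\gamma|\xi|^2$ is convex and lower semicontinuous. Hence $R\ge0$ is a convex, weakly closed condition on $(\rho,m,\Pi)$. By \eqref{gamma} and \eqref{total}, $\cT$ is a convex, weakly lower semicontinuous function of the same variables.

\begin{Lemma}\label{lem compact}
Let $(\rho^0_j,m^0_j,f_j)\to(\rho^0,m^0,f)$ in $\cD\times\cF$. Let $(\rho_j,m_j)$ be weakly continuous on $[0,\infty)$, with locally bounded energy and initial value $(\rho_j^0,m_j^0)$. Assume that they satisfy the continuity equation and $\cE_j(t)\le\cE_j(0)+\cW_j(t)$. Assume also that they satisfy the inviscid momentum equation with force $f_j$, up to an error whose pairing with any fixed trigonometric polynomial tends to zero in $L^1_{\rm loc}([0,\infty))$. Then a subsequence converges weakly, locally uniformly in time, to an admissible subsolution with datum $(\rho^0,m^0,f)$.
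\end{Lemma}

\begin{proof}
By \eqref{work} and Gronwall's inequality, the energies are bounded on bounded time intervals, uniformly in $j$. The equations then show that every Fourier coefficient of $(\rho_j,m_j)$ is equicontinuous in time. This gives a subsequence converging in the stated sense, and $\cW_j\to\cW$ locally uniformly. We may also assume that $m_j\otimes m_j/\rho_j+\rho_j^\gamma\id$ converges weakly-$*$ to some $\Pi$. The limit solves \eqref{sub}. The inequalities $R\ge0$ and $\cT\le\cE(0)+\cW$ follow from the convexity noted above.
\end{proof}

\begin{Lemma}\label{lem exist}
Every datum has an admissible subsolution on $[0,\infty)$.
\end{Lemma}

\begin{proof}
Approximate the datum by smooth data with $\rho_j^0>0$ and with initial velocity in the space $X_j$ of trigonometric polynomials of degree at most $j$. We seek $u_j(t)\in X_j$ and $\rho_j$ which solve the continuity equation exactly and satisfy
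\[
\int_{\T^n}\Big(\rho_j(\partial_tu_j+u_j\cdot\nabla u_j-f_j)+\nabla\rho_j^\gamma+\frac{u_j}{j}\Big)\cdot\varphi\,dx=0\qquad\text{for all }\varphi\in X_j.
\]
Written for $u_j$ and its flow map, regarded as a $C^1$ diffeomorphism, this is an ordinary differential equation with a locally Lipschitz right-hand side. Taking $\varphi=u_j$ gives
\[
\cE_j(t)+\frac1j\int_0^t\|u_j\|_{L^2}^2\,dt'=\cE_j(0)+\cW_j(t).
\]
As $X_j$ is finite-dimensional, this bounds $u_j$ in $L^2_tC^2_x$ on bounded time intervals. Hence the flow map and its inverse stay bounded in $C^1$, the density stays bounded above and below, and $u_j$ stays bounded. The solution is therefore global. The same identity shows that $u_j/j\to0$ in $L^2_{\rm loc}$, so Lemma \ref{lem compact} applies.
\end{proof}

We call a subsolution on $[0,T]$ \emph{strict} if $\rho,m,R,f$ are smooth, $\rho>0$, and $R$ is positive definite. Its \emph{level} is the smooth function $\cT-\cW$.

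\begin{Lemma}\label{lem smooth}
Let $(\rho,m,R)$ be a subsolution on $[0,T_*)$ with a smooth force $f$. Suppose that $\cT\le e+\cW$ a.e., where $e:[0,T_*)\to\R$ is nonincreasing. For any $T<T_*$ there are strict subsolutions $(\rho_\ell,m_\ell,R_\ell,f_\ell)$ on $[0,T]$, with levels $e_\ell$, such that as $\ell\to0$
\begin{itemize}
\item $f_\ell\to f$ and $\cW_\ell\to\cW$ uniformly;
\item $(\rho_\ell,m_\ell)(t)\rightharpoonup(\rho,m)(t)$ and $\limsup e_\ell(t)\le e(t)$ for every $t\in[0,T]$.
\end{itemize}
One can arrange that $e_\ell'<0$. If $e$ is constant, one can instead arrange that $e_\ell'\equiv0$.
\end{Lemma}

\begin{proof}
Let $f_*(t)$ be the spatial mean of $f$. Write $f-f_*=\Dv R_*$ with $R_*$ smooth and symmetric. After adding a multiple of $\id$ we have $R_*>0$ on $[0,T]$. Then $(1,\int_0^tf_*,R_*)$ is a strict subsolution with force $f$. Denote its density, momentum and flux by $(1,m_*,\Pi_*)$.

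Let a bar denote averaging over $(t,t+\ell)\times B_\ell(x)$ with a fixed, rescaled, nonnegative mollifier. Put
\[
(\rho_\ell,m_\ell,\Pi_\ell):=(1-\ell)(\bar\rho,\bar m,\bar\Pi)+\ell(1,m_*,\Pi_*),\qquad
\rho_\ell f_\ell:=(1-\ell)\overline{\rho f}+\ell f.
\]
This solves \eqref{sub}, and Jensen's inequality gives $R_\ell\ge\ell R_*>0$. The value $f_\ell(t,x)$ is a weighted mean of nearby values of $f$. Thus $f_\ell=f+O(\ell)$, and $\cW_\ell=\cW+O(\ell)$. Weak convergence at each time follows from weak continuity.

By the convexity of $\cT$ we have $\cT_\ell\le\bar e+\cW_\ell+C\ell$. Let $e_\ell:=\bar e+C\ell+\ell(T-t)$, or $e_\ell:=e+C\ell$ if a constant level is wanted. Adding to $R_\ell$ the nonnegative, divergence-free matrix $\frac2n(e_\ell+\cW_\ell-\cT_\ell)\id$ makes the level equal to $e_\ell$. Finally, $\bar e$ is nonincreasing and $\bar e\le e$.
\end{proof}

\section{Realization by classical solutions}\label{sec real}

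In this section the time interval $[0,T]$ is fixed. A \emph{flow} is a smooth pair $(\rho,u)$ with $\rho>0$ that solves the continuity equation. Every flow is a classical solution of \eqref{NS} with the force
\[
F_\nu[\rho,u]:=\partial_tu+u\cdot\nabla u+\nabla P'(\rho)-\frac\nu\rho(\Delta u+\beta\nabla\Dv u).
\]
Our objective is the following statement.

\begin{Proposition}\label{prop real}
Let $(\rho,\rho u,R,f)$ be a strict subsolution with level $e$. Assume either that $e'\equiv0$, or that $n=3$ and $e'<0$. Let $\eps>0$ and $1\le q<\infty$. Then for all sufficiently small $\nu>0$, and also for $\nu=0$ if $e'\equiv0$, there is a flow $(\tilde\rho,\tilde u)$ such that, at every time,
\[
\|\tilde\rho-\rho\|_{L^\infty}+\|\tilde\rho\tilde u-\rho u\|_{L^1}+\|F_\nu[\tilde\rho,\tilde u]-f\|_{L^q}+|\cE(\tilde\rho,\tilde\rho\tilde u)-\cT|\le\eps .
\]
\end{Proposition}

The proof uses only that $P$ is smooth with $P''>0$. It therefore holds for all $\gamma>1$, and at any Mach number in the scaling of \cite{CVWY}.

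Put $k(t):=\int\tr R\,dx>0$ and $\lambda(t):=-e'(t)/k(t)$. Since $\cE'=\cW'+\int R:\nabla u\,dx$, we have
\begin{equation}\label{k eq}
\frac{k'}{2k}=-\frac1k\int_{\T^n}R:\nabla u\,dx-\lambda .
\end{equation}
A \emph{bump} is a nonnegative, compactly supported function all of whose positive powers are smooth. Products of rescaled copies of $e^{-1/(1-x^2)}\mathbf 1_{|x|<1}$ are examples.

\subsection*{A single ring}
Let $Z\subset\R^{n-1}$ be a bounded open box and $\mu$ a bump in $Z$. A \emph{ring} is a smooth map $\Gamma(t,\theta,\zeta)$ from $[0,T]\times\T\times\overline Z$ to $\T^n$ such that each $\Gamma(t,\cdot,\cdot)$ is an embedding and
\begin{equation}\label{ring}
|\Gamma_\theta|=a(t,\zeta)\ \text{ is independent of }\theta,\qquad \Gamma_{\theta\theta}\cdot\Gamma_{\zeta_1}\ne0 .
\end{equation}
Its stress $R_\Gamma(t,\cdot)$ is the density of the image of $\Gamma_\theta\otimes\Gamma_\theta\,\mu\,d\theta\,d\zeta$ under $\Gamma(t,\cdot,\cdot)$. This is a smooth function on $[0,T]\times\T^n$. An integration by parts in $\theta$ shows that $\Dv R_\Gamma$ is the density of the image of $\Gamma_{\theta\theta}\,\mu\,d\theta\,d\zeta$. We say that the ring is \emph{adapted} to a velocity field $v$ if
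\begin{equation}\label{adapted}
\partial_ta=-a\Big(\int_\T\tau\cdot\nabla v(t,\Gamma)\,\tau\,d\theta+\lambda\Big),\qquad\tau=\Gamma_\theta/a .
\end{equation}

\begin{Lemma}\label{lem ring}
For every $\eps>0$ there are a flow $(\hat\rho,\hat u)$ and a ring adapted to $\hat u$ such that
\[
|\hat\rho-\rho|+|\hat u-u|+\Big|F_0[\hat\rho,\hat u]+\frac{\Dv R_\Gamma}{\hat\rho}-f\Big|+\Big|\int_{\T^n}\tr R_\Gamma\,dx-k\Big|\le\eps\quad\text{on }[0,T]\times\T^n.
\]
\end{Lemma}

\begin{proof}
{\bf Step 1.} Let $\mathcal P$ be the set of linearly independent pairs $\omega=(p_1,p_2)$ in $\R^n$, positively oriented if $n=2$. It is a connected open set. Dilate the ellipse $p_1\cos\phi+p_2\sin\phi$ so that it has length one, and let $\Lambda_\omega:\T\to\R^n$ be its parametrization by arc length, starting from $\phi=0$. This depends smoothly on $\omega$, and $\Lambda_\omega''\cdot\Lambda_\omega<0$. If $n=3$, let $\mathbf n_\omega=p_1\times p_2/|p_1\times p_2|$. If $n=2$, the variable $\zeta_2$ is to be omitted below.

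The matrices $A_\omega:=\int_\T\Lambda_\omega'\otimes\Lambda_\omega'\,d\theta$ have trace one and tend to $p_1\otimes p_1/|p_1|^2$ as $p_2\to0$. Hence every positive definite matrix lies in the interior of a cone generated by finitely many $A_\omega$. A partition of unity gives
\[
R=\sum_{j=1}^{j_0}\phi_jA_{\omega_j},\qquad 0\le\phi_j\in C^\infty([0,T]\times\T^n),\qquad\sum_j\int_{\T^n}\phi_j\,dx=k.
\]
There are smooth paths $(x^i(t),\omega^i(t))$ in a fixed compact subset of $\T^n\times\mathcal P$ with
\begin{equation}\label{chatter}
dt\,\delta_{(x^i(t),\omega^i(t))}\ \rightharpoonup\ \sum_j\frac{\phi_j(t,x)}{k(t)}\,dt\,dx\,\delta_{\omega_j}\qquad\text{as }i\to\infty.
\end{equation}
Indeed, divide $[0,T]$ into short intervals and $\T^n$ into small cubes. During each interval, let the path rest at each pair (center of a cube, $\omega_j$) for a time equal to the corresponding mass of the right-hand side. Then replace the jumps by smooth transitions whose total duration tends to zero.

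{\bf Step 2.} Let $\ell>0$ be small, let $Z=(\ell,2\ell)\times(-\ell,\ell)^{n-2}$, and normalize $\mu$ by $\int\zeta_1^2\mu\,d\zeta=k(0)$. For a velocity field $v$ put
\[
g_v(t,x,\omega,a,\zeta_2):=\int_\T\Lambda_\omega'\cdot\nabla v\big(t,x+a\Lambda_\omega+\zeta_2\mathbf n_\omega\big)\Lambda_\omega'\,d\theta .
\]
Define $\bar a(t,\zeta)$ by the averaged equation
\begin{equation}\label{abar}
\partial_t\bar a=-\bar a\Big(\frac1k\sum_j\int_{\T^n}\phi_j\,g_u(t,x,\omega_j,\bar a,\zeta_2)\,dx+\lambda\Big),\qquad\bar a(0,\zeta)=\zeta_1 .
\end{equation}
The bracket is bounded, so $\ell/C\le\bar a\le C\ell$. It therefore equals $k^{-1}\int R:\nabla u\,dx+\lambda+O(\ell)$. Comparison with \eqref{k eq} gives
\begin{equation}\label{abar k}
\int_Z\bar a^2\mu\,d\zeta=k+O(\ell).
\end{equation}
Also $\partial_{\zeta_1}\bar a>0$, because $\zeta_1$ is the initial value of a scalar differential equation. For small $\ell$ it follows that
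\begin{equation}\label{Gamma}
\bar\Gamma^i(t,\theta,\zeta):=x^i(t)+\bar a(t,\zeta)\Lambda_{\omega^i(t)}(\theta)+\zeta_2\mathbf n_{\omega^i(t)}
\end{equation}
is a ring. Its stress has the form $\cK(t,\omega^i(t),x-x^i(t))$, where $\cK\ge0$ is smooth, independent of $i$, and supported in $|x|\le C\ell$. Moreover $\int\cK(t,\omega,x)\,dx=A_\omega\int\bar a^2\mu\,d\zeta$. By \eqref{abar k},
\[
\bar R:=\frac1k\sum_j\phi_j*\cK(t,\omega_j,\cdot)=R+O(\ell)\qquad\text{in }C_tC^1_x.
\]

{\bf Step 3.} Keep $\ell$ fixed and define
\[
w^i:=-\int_0^t\Dv(R_{\bar\Gamma^i}-\bar R)\,dt',\qquad
\rho^i:=\rho-\int_0^t\Dv w^i\,dt',\qquad\rho^iu^i:=\rho u+w^i .
\]
By \eqref{chatter} and the Arzel\`a--Ascoli theorem, $w^i\to0$ in $C_tC^N_x$ for every $N$. Thus $(\rho^i,u^i)$ is a flow for large $i$, and it converges to $(\rho,u)$ in these spaces. Let $a^i$ solve
\[
\partial_ta^i=-a^i\big(g_{u^i}(t,x^i(t),\omega^i(t),a^i,\zeta_2)+\lambda\big),\qquad a^i(0,\zeta)=\zeta_1 .
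\]
The functions $a^i$ and $\partial_ta^i$ are bounded in $C_tC^N_\zeta$. By \eqref{chatter}, every limit point solves \eqref{abar}. Hence $a^i\to\bar a$ in $C_tC^N_\zeta$ for every $N$.

Define $\Gamma^i$ by \eqref{Gamma} with $a^i$ in place of $\bar a$. For large $i$ this is a ring adapted to $u^i$, and $R_{\Gamma^i}-R_{\bar\Gamma^i}\to0$ in $C_tC^1_x$. Therefore
\[
\partial_t(\rho^iu^i)+\Dv(\rho^iu^i\otimes u^i+R_{\Gamma^i})+\nabla(\rho^i)^\gamma-\rho^if\ \to\ \Dv(\bar R-R)=O(\ell)
\]
uniformly, while $\int\tr R_{\Gamma^i}\,dx\to k+O(\ell)$. It remains to take $\ell$ small and then $i$ large.
\end{proof}

\subsection*{A fast stream}
A \emph{two-phase flow} consists of the following objects:
\begin{itemize}
\item a flow $(\bar\rho,b)$, which is the surrounding gas;
\item a relatively open set $\Omega\subset[0,T]\times\R\times\R^{n-1}$ and a smooth map $G(t,s,\zeta)$ from $\Omega$ to $\T^n$, such that $(t,G)$ is a diffeomorphism onto its image and $G_t=b(t,G)$;
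\item a smooth function $\sigma$ and a bump $\rho_1$ on $\Omega$, such that
\begin{equation}\label{stream mass}
\partial_t(\rho_1J)+\partial_s(\sigma\rho_1J)=0,\qquad J:=|\det\nabla_{s,\zeta}G|.
\end{equation}
\end{itemize}
Thus the curves $\zeta=\text{const}$ are material lines of the surrounding gas, and a stream of density $\rho_1$ runs along them with $\dot s=\sigma$. We use $G$ to regard functions on $\Omega$ as functions of $(t,x)$. When $\partial_t$ is applied to a function on $\Omega$, it is taken at fixed $(s,\zeta)$. The total density, the mass fraction of the stream, its relative velocity and its relative acceleration are
\begin{equation}\label{A}
\varrho:=\bar\rho+\rho_1,\qquad c:=\frac{\rho_1}{\varrho},\qquad V:=\sigma G_s,\qquad
\cA:=\sigma G_{ts}+(\partial_t+\sigma\partial_s)V .
\end{equation}
Note that $\cA=(\partial_t+\sigma\partial_s)^2G-G_{tt}$. The force acting on the mixture is
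\[
\bar f:=F_0[\bar\rho,b]+\nabla\big(P'(\varrho)-P'(\bar\rho)\big)+c\cA .
\]
We shall split the relative acceleration on $\Omega$ into smooth parts, a lift, a drag and an error:
\begin{equation}\label{split}
\cA=L-\lambda V+E,\qquad L\cdot G_s=0,\qquad L\cdot G_{\zeta_1}\ne0 .
\end{equation}

\begin{Lemma}\label{lem stream}
Let $(\hat\rho,\hat u)$ be a flow and $\Gamma$ a ring adapted to $\hat u$. For all small $h>0$ there is a two-phase flow satisfying \eqref{split} such that, uniformly as $h\to0$,
\begin{gather*}
\varrho=\hat\rho+O(h),\quad b=\hat u+O(h),\quad c=O(h^2),\quad V=O(1/h),\quad E=O(1),\\
\bar f=F_0[\hat\rho,\hat u]+\frac{\Dv R_\Gamma}{\hat\rho}+O(h),\qquad\int_{\T^n}\rho_1|V|^2\,dx=\int_{\T^n}\tr R_\Gamma\,dx+O(h).
\end{gather*}
\end{Lemma}

\begin{proof}
{\bf Step 1.} We begin with the surrounding gas. Let $\psi(\xi)$ be a bump in $|\xi|<1/4$ with integral one. Let $Q(t,\theta,\cdot)$ be the density of the image of
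\[
\Gamma_{\theta\theta}(t,\theta+\xi,\zeta)\,\psi(\xi)\mu(\zeta)\,d\xi\,d\zeta
\]
under $(\xi,\zeta)\mapsto\Gamma(t,\theta+\xi,\zeta)$. It is smooth, and its mean in $\theta$ is $\Dv R_\Gamma$. So there is a smooth $\Psi(t,\theta,x)$, periodic in $\theta$, with $\Psi_{\theta\theta}=\Dv R_\Gamma-Q$. Set
\[
\bar\rho:=\hat\rho-h^2\Dv\Psi(t,t/h,x),\qquad\bar\rho b:=\hat\rho\hat u+h^2\frac{d}{dt}\Psi(t,t/h,x).
\]
This is a flow. It equals $(\hat\rho,\hat u)+O(h)$ in $C_tC^1_x$, and
\begin{equation}\label{ambient}
F_0[\bar\rho,b]=F_0[\hat\rho,\hat u]+\frac{\Dv R_\Gamma-Q(t,t/h,x)}{\hat\rho}+O(h).
\end{equation}

{\bf Step 2.} Next we lay the material lines. Call a quantity \emph{regular}, and denote it by $\mathrm{reg}$, if it is a smooth function of $h$, $t$, $\theta=t/h$ and the remaining variables, which is periodic in $\theta$ and smooth up to $h=0$. Its time derivative is then $O(1/h)$. The field $b$ is regular. Extend $\Gamma$, and the smooth function representing $b$, to a slightly larger time interval.

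Let $t\mapsto G(t,s,\zeta)$ be the trajectory of $b$ which passes through $\Gamma(s,s/h,\zeta)$ at time $s$. Then $G(t,t+h\xi,\zeta)=y(0)$, where
\[
y'(\xi')=h\,b(t+h\xi',y(\xi')),\qquad y(\xi)=\Gamma(t+h\xi,\theta+\xi,\zeta).
\]
Smooth dependence on parameters gives, for $|\xi|\le1$,
\[
G(t,t+h\xi,\zeta)=\Gamma(t,\theta+\xi,\zeta)+h\,\mathrm{reg}.
\]
Differentiating in $\xi$ and using \eqref{ring}, we find a smooth function $a_1$, periodic in $\theta$, with
\begin{equation}\label{Gs}
h|G_s|(t,t+h\xi,\zeta)=a(t,\zeta)+h\,a_1(t,\theta,\xi,\zeta)+h^2\,\mathrm{reg}.
\end{equation}

{\bf Step 3.} Let the particle of the stream with label $(\xi,\zeta)$ be located at
\[
s=S(t,\xi,\zeta):=t+h\xi+h^2B(t,t/h,\xi,\zeta),
\]
where the smooth function $B$, periodic in $\theta$ and independent of $h$, will be chosen shortly. Let $\Omega$ consist of the points $(t,S,\zeta)$ with $0\le t\le T$, $|\xi|<1/4$ and $\zeta\in Z$. Then
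\begin{equation}\label{position}
G(t,S,\zeta)=\Gamma(t,\theta+\xi,\zeta)+h\,\mathrm{reg}.
\end{equation}
For small $h$ we have $S_\xi>0$, and \eqref{position} is an embedding in $(\xi,\zeta)$. Hence $(t,G)$ is a diffeomorphism of $\Omega$ onto its image. Define $\sigma(t,S,\zeta):=S_t$, and let $\rho_1$ be the density of the image of $h^2\psi\mu\,d\xi\,d\zeta$ under \eqref{position}. Then $\rho_1$ is a bump, \eqref{stream mass} holds, and $\rho_1=O(h^2)$ in $C_tC^1_x$.

Write $V=U\tau$ with $\tau=G_s/|G_s|=\Gamma_\theta/a+O(h)$. The leading term in \eqref{Gs} does not depend on $\xi$. So, along a particle,
\[
U=S_t\,|G_s|(t,S,\zeta)=\frac ah+a_1+aB_\theta+h\,\mathrm{reg}.
\]
Since $G_{ts}=\nabla b\,G_s$, formula \eqref{A} gives $\cA\cdot\tau=\frac{dU}{dt}+U\,\tau\cdot\nabla b\,\tau$. Therefore
\[
\cA\cdot\tau+\lambda U=\frac1h\Big(aB_{\theta\theta}+\partial_\theta a_1+\Big[\partial_ta+\frac1a\Gamma_\theta\cdot\nabla\hat u(t,\Gamma)\,\Gamma_\theta+\lambda a\Big]\Big)+O(1),
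\]
where $\Gamma$ is evaluated at $(t,\theta+\xi,\zeta)$. By \eqref{adapted}, the square bracket has mean zero in $\theta$. We can thus choose a periodic $B$ for which the coefficient of $1/h$ vanishes. Put
\[
L:=\cA-(\cA\cdot\tau)\tau,\qquad E:=(\cA\cdot\tau+\lambda U)\tau=O(1).
\]
By \eqref{ambient}, $G_{tt}=O(1)$. Differentiating \eqref{position} twice in time, we get $h^2\cA=\Gamma_{\theta\theta}+O(h)$. Consequently $h^2L\cdot G_{\zeta_1}=\Gamma_{\theta\theta}\cdot\Gamma_{\zeta_1}+O(h)\ne0$, which completes \eqref{split}. It also follows that $\rho_1\cA=Q(t,t/h,\cdot)+O(h)$. Together with \eqref{ambient}, this gives the formula for $\bar f$. Finally,
\[
\int_{\T^n}\rho_1|V|^2\,dx=\iint h^2U^2\psi\mu\,d\xi\,d\zeta=\int_Za^2\mu\,d\zeta+O(h),
\]
and the last integral is $\int\tr R_\Gamma\,dx$.
\end{proof}

\subsection*{From two phases to one}
The last lemma of the construction separates the two phases on a fine scale.

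\begin{Lemma}\label{lem layers}
Consider a two-phase flow with $c\le1/4$ that satisfies \eqref{split}. Assume either that $\lambda\equiv0$, or that $n=3$ and $\lambda>0$. Let $\eps>0$ and $1\le q<\infty$. For all sufficiently small $\nu>0$, and also for $\nu=0$ if $\lambda\equiv0$, there is a flow $(\tilde\rho,\tilde u)$ such that, at every time,
\begin{gather*}
\|\tilde\rho-\varrho\|_{L^\infty}\le\eps,\qquad\|\tilde u-b\|_{L^1}\le\int_{\T^n} c|V|\,dx+\eps,\\
\|F_\nu[\tilde\rho,\tilde u]-\bar f\|_{L^q}\le\Big(2\int_{\T^n} c|E|^q\,dx\Big)^{1/q}+\eps,\\
\Big|\cE(\tilde\rho,\tilde\rho\tilde u)-\cE(\varrho,\varrho b)-\int_{\T^n}\rho_1\Big(b\cdot V+\frac12|V|^2\Big)dx\Big|\le\eps .
\end{gather*}
\end{Lemma}

\begin{proof}
Put $r:=\varrho J$. Since $G_t=b(t,G)$, we have $\partial_t(\bar\rho J)=0$. Together with \eqref{stream mass} this gives
\begin{equation}\label{rc}
\partial_tr+\partial_s(r\sigma c)=0,\qquad r\,\partial_tc+(1-c)\,\partial_s(r\sigma c)=0 .
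\end{equation}
Since $L\cdot G_s=0$, we can write $L=\sum_iL_i\nabla\zeta_i$ with $L_i=L\cdot G_{\zeta_i}$. Here $\nabla$ is the gradient in $x$. All constants below may depend on the two-phase flow.

{\bf Step 1.} We reduce the lemma to a problem on a periodic cell. A \emph{profile} is a smooth, compactly supported function of $(t,s,\zeta,Y)\in\Omega\times\T^{n-1}$. We write $\langle\cdot\rangle$ for the mean in $Y$. Suppose that scalar profiles $\chi,\Sigma$ and an $\R^{n-1}$-valued profile $W$ satisfy
\begin{equation}\label{cell}
\langle\chi\rangle=c,\qquad\langle\Sigma\rangle=0,\qquad\langle W\rangle=0,\qquad\partial_s\big(r\sigma(\chi-c)\big)+r\Dv_YW=0 .
\end{equation}
Set
\[
\Psi^0:=\frac{J}{P''(\varrho)}\nabla_Y\Delta_Y^{-1}\Sigma,\qquad\Psi^1:=r\sigma\nabla_Y\Delta_Y^{-1}(\chi-c).
\]
The field $rW+\partial_s\Psi^1$ has zero mean and zero divergence in $Y$. If $n=3$, it equals $\nabla_Y^\perp\Psi^2$ for a profile $\Psi^2$. If $n=2$, it vanishes, and we omit $\Psi^2$. For small $\eta>0$, substitute $Y=\zeta/\eta$ and then define
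\begin{gather*}
\tilde r:=r+\eta^2\Dv_\zeta\Psi^0,\qquad\jmath_0:=r\sigma c+\eta\Dv_\zeta\Psi^1,\\
\jmath:=-\eta^2\partial_t\Psi^0-\eta\,\partial_s\Psi^1+\eta^2\nabla_\zeta^\perp\Psi^2 .
\end{gather*}
By \eqref{rc}, $\partial_t\tilde r+\partial_s\jmath_0+\Dv_\zeta\jmath=0$. This is the continuity equation, written in the coordinates $G$, for
\[
\tilde\rho:=\frac{\tilde r}{J},\qquad\tilde u:=b+\frac1{\tilde r}\Big(\jmath_0G_s+\sum_i\jmath_iG_{\zeta_i}\Big).
\]
Outside a compact subset of $\Omega$ this pair equals $(\bar\rho,b)$. It therefore extends to a flow.

In the rest of this step, $O(\eta^k)$ stands for $\eta^k$ times a smooth function of $(\eta,t,s,\zeta,Y)$. We have
\begin{equation}\label{expand}
\tilde\rho=\varrho+\frac{\eta\,\Sigma}{P''(\varrho)}+O(\eta^2),\qquad\tilde u=b+\chi V+O(\eta),
\end{equation}
as well as $\jmath_0/\tilde r=\sigma\chi+O(\eta)$ and $\jmath/\tilde r=\eta W+O(\eta^2)$. Thus the material derivative of $\tilde u$ acts on functions of $(t,s,\zeta,Y)$ as $D+O(\eta)$, where
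\[
D:=\partial_t+\sigma\chi\,\partial_s+W\cdot\nabla_Y .
\]
From $b=G_t$ and \eqref{A} we compute
\[
D(b+\chi V)=G_{tt}+\chi\cA+(D\chi)V-\chi(1-\chi)\,\sigma\partial_sV .
\]
By \eqref{expand}, $\nabla P'(\tilde\rho)=\nabla P'(\varrho)+\sum_i\partial_{Y_i}\Sigma\,\nabla\zeta_i+O(\eta)$. Now let $\nu=\kappa\eta^2$ with $\kappa\ge0$ fixed. Since $V\cdot\nabla\zeta_i=0$, we have $\Dv\tilde u=O(1)$, and so $\nu\nabla\Dv\tilde u=O(\eta)$. Moreover,
\[
\frac{\nu}{\tilde\rho}\Delta\tilde u=\kappa(\cL\chi)V+O(\eta),\qquad\cL:=\frac1\varrho\sum_{i,j}(\nabla\zeta_i\cdot\nabla\zeta_j)\,\partial_{Y_i}\partial_{Y_j}.
\]
Collecting terms and using \eqref{split}, we obtain
\begin{equation}\label{residual}
\begin{split}
F_\nu[\tilde\rho,\tilde u]-\bar f={}&(\chi-c)E+\sum_i\big[(\chi-c)L_i+\partial_{Y_i}\Sigma\big]\nabla\zeta_i\\
&+\big[D\chi-\kappa\cL\chi-\lambda(\chi-c)\big]V-\chi(1-\chi)\,\sigma\partial_sV+O(\eta).
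\end{split}
\end{equation}
Away from the supports of the profiles, the left-hand side is bounded by $C\nu$.

We shall find $\kappa$ and profiles satisfying \eqref{cell}, with $|\chi|\le2$, such that the quantities
\begin{equation}\label{goal}
\chi-\chi^\sharp,\qquad(\chi-c)L_i+\partial_{Y_i}\Sigma,\qquad D\chi-\kappa\cL\chi-\lambda(\chi-c)
\end{equation}
are as small as we please in $L^q(dY)$, uniformly in $(t,s,\zeta)$. Here $\chi^\sharp$ is the indicator function of a subset of the cell of measure $c$. The profiles will be supported over a fixed compact subset of $\Omega$. We shall have $\kappa=0$ if $\lambda\equiv0$, and $\kappa>0$ otherwise.

This implies the lemma. Indeed, as $\eta\to0$, the integral in $x$ of a continuous, compactly supported function of $(t,s,\zeta,\zeta/\eta)$ converges to the integral of its mean in $Y$, uniformly in $t$. The four estimates then follow from \eqref{expand} and \eqref{residual}, because $\langle\chi^\sharp\rangle=\langle(\chi^\sharp)^2\rangle=c$ and $\langle|\chi^\sharp-c|^q\rangle\le2c$. If $\kappa>0$, we take $\eta=\sqrt{\nu/\kappa}$. If $\kappa=0$, we obtain the statement for $\nu=0$, and the same flow serves for all small $\nu$.

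{\bf Step 2.} We construct the layers. Let $H$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, such that $H'$ is even and is nonincreasing on $[0,\infty)$. For $0<\delta<1/8$ and $|y|\le1/2$ put
\begin{gather*}
\chi^0:=H\Big(\frac{y+c/2}{\delta}\Big)-H\Big(\frac{y-c/2}{\delta}\Big)+\delta c\cos2\pi y,\\
\Phi:=\int_0^y(\chi^0-c)\,dy',\qquad W^0:=-\frac1r\,\partial_s(r\sigma\Phi).
\end{gather*}
The function $\chi^0$ is even in $y$ and has mean $c$. Hence $\chi^0,\Phi,W^0$ are smooth and periodic in $y$, and $\Phi,W^0$ are odd. All three vanish outside the support of $c$ and are bounded independently of $\delta$. Also
\begin{equation}\label{cell 1d}
\partial_s\big(r\sigma(\chi^0-c)\big)+r\,\partial_yW^0=0 .
\end{equation}
Clearly $\chi^0-\mathbf 1_{|y|<c/2}\to0$ in $L^q(dy)$ as $\delta\to0$, uniformly on $\Omega$. With $D^0:=\partial_t+\sigma\chi^0\partial_s+W^0\partial_y$, we claim that
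\begin{equation}\label{D0}
\|D^0\chi^0\|_{L^q(dy)}\le C\delta^{1/(2q)}.
\end{equation}

The operator $D^0$ applied to the cosine term gives $O(\delta)$. Applied to the other two terms, it gives a function supported in the layers $\big||y|-c/2\big|\le\delta$. By symmetry it is enough to consider $y\ge0$.

Suppose first that $c>2\delta$. In the layer $|y-c/2|\le\delta$ the first term of $\chi^0$ is constant, and
\[
\Phi=\tfrac12c(1-c)+O(\delta),\qquad\partial_c\Phi=\tfrac12(1-\chi^0-c)+O(\delta).
\]
Therefore, by \eqref{rc},
\begin{align*}
rD^0\Big(y-\frac c2\Big)&=-\Phi\,\partial_s(r\sigma)-r\sigma\,\partial_c\Phi\,\partial_sc-\frac r2\big(\partial_tc+\sigma\chi^0\partial_sc\big)\\
&=-\frac12\big[(1-c)\,\partial_s(r\sigma c)+r\,\partial_tc\big]+O(\delta)=O(\delta).
\end{align*}
So $D^0\chi^0$ is bounded in the layer.

Suppose next that $c\le2\delta$. Since $c^{1/(2q)}$ is smooth, $|\partial_tc|+|\partial_sc|\le C\delta^{1-1/(2q)}$. The same bound holds for $W^0$, because $|\Phi|\le C\delta$ and $|\partial_c\Phi|\le C$. Hence $|D^0\chi^0|\le C\delta^{-1/(2q)}$ in the layers. They have measure at most $4\delta$, so \eqref{D0} follows in both cases.

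If $n=2$, then $\lambda\equiv0$, and we are done by taking $Y=y$, $\chi=\chi^0$, $W=W^0$, $\Sigma=-L_1\Phi$ and $\kappa=0$. From now on $n=3$.

{\bf Step 3.} We add a fine shear to produce the drag. Let $\varpi\in C_c^\infty(\Omega)$ be equal to one on the support of $c$, and put $g:=|\nabla\zeta_2|^2/\varrho>0$.

As functions of $(c,y)\in[0,1/4]\times\T$, both $\Phi$ and $\partial_y\chi^0$ vanish at $c=0$ and at $y=0,1/2$. They are therefore smooth multiples of $c\sin2\pi y$. For $0\le y\le1/2$ we have
\[
-\partial_y\chi^0\ge2\pi\delta c\sin2\pi y,\qquad\Phi\ge\frac{\delta c}{2\pi}\sin2\pi y .
\]
The first inequality comes from the monotonicity of $H'$. The second follows from the first by concavity, as $\partial_y^2\Phi=\partial_y\chi^0$. Consequently $-\Phi/\partial_y\chi^0$ extends to a smooth positive function of $(c,y)$. Define the smooth functions
\[
w:=\varpi\Big(-\frac{2g\lambda\Phi}{\partial_y\chi^0}\Big)^{1/2},\qquad\alpha_1:=-\frac{w\,\partial_y\chi^0}{g},\qquad\alpha_2:=\frac{w\,\partial_y\alpha_1-\alpha_1\partial_yw}{8g}.
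\]
They vanish if $\lambda\equiv0$, and in all cases $\frac12w\alpha_1=\lambda\Phi$.

For $N$ large, $K\in2\pi\mathbb N$ and $(y,z)\in\T^2$, set
\[
\chi:=\chi^0+\frac{\alpha_1}{N}\sin Kz+\frac{\alpha_2}{N^2}\cos2Kz,\qquad W^y:=W^0+Nw\sin Kz .
\]
By \eqref{cell 1d}, there is a unique $W^z$ with mean zero in $z$ such that
\begin{equation}\label{cell 2d}
\partial_s\big(r\sigma(\chi-c)\big)+r\big(\partial_yW^y+\partial_zW^z\big)=0 .
\end{equation}
It satisfies $KW^z=N\,\partial_yw\cos Kz+O(1/N)$. Here and below, $O(1/N)$ is uniform in $K$. With $D^1:=\partial_t+\sigma\chi\partial_s+W^y\partial_y+W^z\partial_z$ we find
\[
D^1\chi=D^0\chi^0+Nw\,\partial_y\chi^0\sin Kz+w\,\partial_y\alpha_1\sin^2Kz+\alpha_1\partial_yw\cos^2Kz+O(1/N).
\]
Take $\kappa:=N^2/K^2$ if $\lambda>0$, and $\kappa:=0$ if $\lambda\equiv0$. In both cases
\[
-\kappa g\,\partial_z^2\chi=Ng\alpha_1\sin Kz+4g\alpha_2\cos2Kz .
\]
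When the last two formulas are added, the explicit oscillating terms cancel by the choice of $\alpha_1$ and $\alpha_2$. Since $\frac12\partial_y(w\alpha_1)=\lambda(\chi^0-c)$, we are left with
\begin{equation}\label{drag}
D^1\chi-\kappa g\,\partial_z^2\chi-\lambda(\chi-c)=D^0\chi^0+O(1/N).
\end{equation}

{\bf Step 4.} We tilt the layers so that they are orthogonal to $L$ on most of the cell. Choose smooth functions $\Theta,\Xi$ on $\T$ with $0\le\Xi\le1$, such that $\Xi=1$ outside a set of measure $\delta$, $\Theta$ has mean zero, and $\Theta'=1$ on the support of $\Xi$. Let $\vartheta:=\varpi L_2/L_1$. For a large integer $M$ substitute
\[
y=M\big(Y_1+\vartheta\,\Theta(Y_2)\big),\qquad z=Y_2 .
\]
This map of $\T^2$ preserves Lebesgue measure. It turns $\chi$ into a profile with mean $c$, and $\mathbf 1_{|y|<c/2}$ into the function $\chi^\sharp$. Define
\begin{gather*}
\widetilde W_1:=\frac{W^y}{M}-(\partial_t\vartheta+\sigma\chi\,\partial_s\vartheta)\,\Theta-\vartheta\,\Theta'W^z,\qquad\widetilde W_2:=W^z,\\
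\Sigma:=-\frac{L_1}{M}\,\Phi(y)\,\Xi(z).
\end{gather*}
By the chain rule, $\partial_t+\sigma\chi\partial_s+\widetilde W\cdot\nabla_Y$ is the operator $D^1$, and \eqref{cell 2d} becomes the last equation in \eqref{cell}, with $\widetilde W$ in place of $W$. We have $\langle\Sigma\rangle=\langle\widetilde W_2\rangle=0$. Also $\langle W^y\rangle=\langle\Theta\rangle=\langle\chi^0\Theta\rangle=0$, so $\langle\widetilde W_1\rangle=O(1/K)$, with a constant depending on $\delta,M,N$. Thus $W:=\widetilde W-\langle\widetilde W\rangle$ satisfies \eqref{cell}.

As $\partial_{Y_1}\chi$ is bounded independently of $K$, we get $D\chi=D^1\chi+O(1/K)$. The only term of order $K^2$ in $\cL\chi$ is $g\,\partial_z^2\chi$. Hence \eqref{drag} gives
\[
D\chi-\kappa\cL\chi-\lambda(\chi-c)=D^0\chi^0+O(1/N)+O(1/K).
\]
Finally,
\[
\partial_{Y_i}\Sigma=-L_i(\chi^0-c)\,\Xi+O(1/M),\qquad i=1,2,
\]
with a constant depending on $\delta$. Choose $\delta$ small, then $M$ and $N$ large, and then $K$ large. By \eqref{D0}, all three quantities in \eqref{goal} are then as small as required.
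\end{proof}

\begin{proof}[Proof of Proposition \ref{prop real}]
Apply Lemma \ref{lem ring} with a small tolerance, and then Lemma \ref{lem stream}. The resulting two-phase flow satisfies
\[
\int_{\T^n} c|E|^q\,dx=O(h^2),\qquad\int_{\T^n} c|V|\,dx=O(h),\qquad\int_{\T^n}\rho_1\,b\cdot V\,dx=O(h).
\]
For small $h$, moreover, $(\varrho,b,\bar f)$ is uniformly close to $(\rho,u,f)$, and $\int\rho_1|V|^2\,dx$ is uniformly close to $k$. Fix such an $h$ and apply Lemma \ref{lem layers}. Since $\cT=\cE(\rho,\rho u)+k/2$, the proposition follows.
\end{proof}

\section{Proofs of the main results}\label{sec pf}

We need three more lemmas. The first one upgrades weak convergence.

\begin{Lemma}\label{lem strong}
Let $(\rho_j,m_j)$ and $(\rho,m)$ belong to $\cD$. If $(\rho_j,m_j)\to(\rho,m)$ in distributions and $\limsup\cE(\rho_j,m_j)\le\cE(\rho,m)$, then $(\rho_j,m_j)\to(\rho,m)$ in $\cD$.
\end{Lemma}

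\begin{proof}
Both parts of the energy are weakly lower semicontinuous, so both converge. Uniform convexity gives $\rho_j\to\rho$ in $L^\gamma$. Any weak $L^2$ limit $w$ of $m_j/\sqrt{\rho_j}$ then satisfies $\sqrt\rho\,w=m$ and $\|w\|_{L^2}\le\|m/\sqrt\rho\|_{L^2}$. Hence $w=m/\sqrt\rho$, and the convergence is strong because the norms converge.
\end{proof}

The second lemma combines Sections \ref{sec sub} and \ref{sec real}.

\begin{Lemma}\label{lem approx}
Under the assumptions of Lemma \ref{lem smooth}, let $n=3$. For all small $\nu>0$ there are classical solutions $(\rho_\nu,u_\nu,f_\nu)$ of \eqref{NS} on $[0,T]$ such that, as $\nu\to0$,
\begin{itemize}
\item $f_\nu\to f$ in $C([0,T];L^q)$ for every $q<\infty$;
\item $(\rho_\nu,\rho_\nu u_\nu)(t)\rightharpoonup(\rho,m)(t)$ for every $t$, with convergence in $\cD$ at each $t$ such that $\cE(t)=e(t)+\cW(t)$.
\end{itemize}
If $e$ is constant and $n=2$ or $3$, the same holds for a sequence of classical solutions of the Euler equations.
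\end{Lemma}

\begin{proof}
Apply Proposition \ref{prop real} with $\eps=1/j$ and $q=j$ to the strict subsolution of Lemma \ref{lem smooth} with $\ell=1/j$. In the viscous case we obtain solutions for $0<\nu\le\nu_j$, and we may assume that $\nu_j$ decreases to zero. For $\nu_{j+1}<\nu\le\nu_j$ we use the $j$-th construction. In the inviscid case we use constant levels and $\nu=0$.

The forces converge as stated, and the states converge in distributions at every time. The upper limit of the energies at time $t$ is at most $e(t)+\cW(t)$. Lemma \ref{lem strong} completes the proof.
\end{proof}

The third lemma is the usual relative energy estimate \cite{Da,GSW}.

\begin{Lemma}\label{lem stable}
Suppose that a datum has a classical solution $(r,U,g)$ of the Euler equations on $[0,T]$, and let $\eps>0$. This datum has an open neighborhood in $\cD\times\cF$ with the following property. Every admissible subsolution with datum in that neighborhood satisfies
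\begin{equation}\label{stable}
d\big((\rho,m)(t),(r,rU)(t)\big)\le\eps,\qquad0\le\cE(0)+\cW(t)-\cE(t)\le\eps
\end{equation}
for all $t\le T$ at which it is defined.
\end{Lemma}

\begin{proof}
Write $u=m/\rho$ and $P(\rho|r)=P(\rho)-P(r)-P'(r)(\rho-r)$, and put
\[
\cH(t):=\big[\cE(0)+\cW(t)-\cE(t)\big]+\int_{\T^n}\frac12\rho|u-U|^2+P(\rho|r)\,dx .
\]
Both terms are nonnegative, and the first is at least $\frac12\int\tr R$ for a.e.\ $t$. We also have
\[
\cH=\cE(0)+\cW+\int_{\T^n}\rho\Big(\frac12|U|^2-P'(r)\Big)-m\cdot U+r^\gamma\,dx .
\]
By \eqref{sub}, $\cH$ is therefore absolutely continuous. Using the equations for $(r,U)$, we obtain
\begin{align*}
\cH'={}&-\int_{\T^n}\nabla U:\big(\rho(u-U)\otimes(u-U)+R\big)-(\gamma-1)\int_{\T^n} P(\rho|r)\Dv U\,dx\\
&+\int_{\T^n}\rho(u-U)\cdot(f-g)\,dx .
\end{align*}
By \eqref{work}, the energy is bounded on $[0,T]$, uniformly for data near the given one. Hence $\cH'\le C\cH+C\|f-g\|_{L^{q_0}}$. By Gronwall's inequality, $\sup\cH\to0$ as the datum tends to the given one, uniformly over all admissible subsolutions. Since $r$ is bounded above and below, smallness of $\cH$ implies smallness of $\|\rho-r\|_{L^\gamma}$. It then implies smallness in $L^2$ of $\sqrt\rho\,u-\sqrt r\,U=\sqrt\rho\,(u-U)+(\sqrt\rho-\sqrt r)U$.
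\end{proof}

\begin{proof}[Proof of Theorem \ref{thm generic}]
The map $(\rho,m)\mapsto(\rho,m/\sqrt\rho)$ identifies $\cD$ with the set of $(\rho,w)\in L^\gamma\times L^2$ such that
\[
\rho\ge0,\qquad\inf_{j\in\mathbb N}\int_{\T^n}|w|\,(1-j\rho)_+\,dx=0 .
\]
This is a $G_\delta$ subset of a separable Banach space. So $\cD\times\cF$ is separable and completely metrizable. Smooth data with positive density are dense in it.

Take such a datum and $T<\infty$. Lemma \ref{lem exist} provides an admissible subsolution, to which we apply Lemma \ref{lem approx} with $e\equiv\cE(0)$. We obtain classical solutions of the Euler equations on $[0,T]$. Their initial states converge in $\cD$ to the given one, and their forces $f_j$ converge to $f$ in $C([0,T];L^q)$. Extend $f_j$ to $t>T$ by $f(t)+f_j(T)-f(T)$. Then $f_j\to f$ in $\cF$. This proves that the set $\mathcal C_T$ of data with a classical solution on $[0,T]$ is dense.

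For $j\in\mathbb N$, let $\mathcal O_j$ be the union, over all data in $\mathcal C_j$, of the neighborhoods given by Lemma \ref{lem stable} with $T=j$ and $\eps=1/j$. It is open and dense. By Baire's theorem, $\mathcal G:=\bigcap_j\mathcal O_j$ is a dense $G_\delta$ set.

Fix a datum in $\mathcal G$. By Lemma \ref{lem exist} it has a global admissible subsolution $(\rho,m,R)$. For every $j$, all admissible subsolutions with this datum satisfy \eqref{stable} for $t\le j$, with $\eps=1/j$ and with one and the same classical solution. Let $j\to\infty$. The first inequality in \eqref{stable} shows that all of them have the same density and momentum. It also shows that $(\rho,m)$ is a locally uniform limit of continuous curves in $\cD$, and hence is continuous. The second inequality gives $\cE(t)=\cE(0)+\cW(t)$ for all $t$, which forces $R=0$. This proves the first two assertions.

Let $(\rho_j,m_j)$ be as in the third assertion. The energy inequality gives $\nu_j\nabla u_j\to0$ in $L^2_{\rm loc}$. By Lemma \ref{lem compact} and the uniqueness just proved, the whole sequence converges weakly to $(\rho,m)$, locally uniformly in time. If $t_j\to t$, then $(\rho_j,m_j)(t_j)\rightharpoonup(\rho,m)(t)$ and
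\[
\limsup_{j\to\infty}\cE_j(t_j)\le\cE(0)+\cW(t)=\cE(t).
\]
By Lemma \ref{lem strong}, $(\rho_j,m_j)(t_j)\to(\rho,m)(t)$ in $\cD$. Since the limit is continuous in time, the convergence in $\cD$ is locally uniform.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm universal}]
Assume (a), and let $I$ be the set of times named there. Apply Lemma \ref{lem approx} with $R=0$, $f=0$ and
\[
e(t):=\inf\{\cE(t'):\ t'\in I,\ t'\le t\}.
\]
Since $e=\cE$ on $I$, we obtain (b). If $\cE(t)=\cE(0)$ for a.e.\ $t$, the last statement of that lemma, with $e\equiv\cE(0)$, gives the approximation by inviscid classical solutions.

Conversely, every classical solution of \eqref{NS} satisfies
\[
\cE_\nu(t)+\nu\int_0^t\int_{\T^n}|\nabla u_\nu|^2+\beta(\Dv u_\nu)^2\,dx\,dt'=\cE_\nu(0)+\cW_\nu(t).
\]
Under the convergence in (b), estimate \eqref{work} shows that the energies are bounded and that $\cW_\nu\to0$ uniformly on $[0,T]$. The functions $\cE_\nu-\cW_\nu$ are nonincreasing, and they are constant if $\nu=0$. They converge to $\cE(t)$ at $t=0$ and at a.e.\ $t\in(0,T)$. Letting $T\to T_*$ along a sequence proves both converse statements.
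\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} D. W. Boutros, S. Markfelder, Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data, arXiv:2606.14308.

\bibitem{BFH} D. Breit, E. Feireisl, M. Hofmanov\'a, Solution semiflow to the isentropic Euler system, Arch. Ration. Mech. Anal. 235 (2020), 167--194.

\bibitem{Br} Y. Brenier, A homogenized model for vortex sheets, Arch. Ration. Mech. Anal. 138 (1997), 319--353.

\bibitem{BD} E. Bru\`e, C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations, Comm. Math. Phys. 400 (2023), 1507--1533.

\bibitem{BV} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, Ann. of Math. (2) 189 (2019), 101--144.

\bibitem{CP} G.-Q. Chen, M. Perepelitsa, Vanishing viscosity limit of the Navier--Stokes equations to the Euler equations for compressible fluid flow, Comm. Pure Appl. Math. 63 (2010), 1469--1504.

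\bibitem{CVWY} R. M. Chen, A. Vasseur, D. Wang, C. Yu, Universality in the low Mach number limit via a convex integration framework, arXiv:2601.19744.

\bibitem{CVY} R. M. Chen, A. Vasseur, C. Yu, Global ill-posedness for a dense set of initial data to the isentropic system of gas dynamics, Adv. Math. 393 (2021), Paper No. 108057.

\bibitem{Ch} A. Cheskidov, Dissipation anomaly and anomalous dissipation in incompressible fluid flows, arXiv:2311.04182.

\bibitem{ChP} A. Cheskidov, Q. Peng, Anomalous dissipation at Onsager-critical regularity, arXiv:2512.24568.

\bibitem{CDK} E. Chiodaroli, C. De Lellis, O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, Comm. Pure Appl. Math. 68 (2015), 1157--1190.

\bibitem{CF} E. Chiodaroli, E. Feireisl, On the density of ``wild'' initial data for the barotropic Euler system, Ann. Mat. Pura Appl. (4) 203 (2024), 1809--1817.

\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, Arch. Ration. Mech. Anal. 70 (1979), 167--179.

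\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010), 225--260.

\bibitem{Fe} E. Feireisl, The Euler system of gas dynamics, arXiv:2603.29619.

\bibitem{Ga} L. Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100.

\bibitem{GSW} P. Gwiazda, A. \'Swierczewska-Gwiazda, E. Wiedemann, Weak-strong uniqueness for measure-valued solutions of some compressible fluid models, Nonlinearity 28 (2015), 3873--3890.

\bibitem{KV} M.-J. Kang, A. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems, Invent. Math. 224 (2021), 55--146.

\bibitem{Li} P.-L. Lions, Mathematical topics in fluid mechanics, Vol. 1: Incompressible models, Oxford University Press, 1996.

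\bibitem{MK} S. Markfelder, C. Klingenberg, The Riemann problem for the multidimensional isentropic system of gas dynamics is ill-posed if it contains a shock, Arch. Ration. Mech. Anal. 227 (2018), 967--994.

\bibitem{Sh1} A. Shnirelman, Generalized fluid flows, their approximation and applications, Geom. Funct. Anal. 4 (1994), 586--620.

\bibitem{Sh2} A. Shnirelman, On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1999), Exp. No. 13, 8 pp.

\bibitem{Si} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, Comm. Math. Phys. 101 (1985), 475--485.

\bibitem{SvW} H. Sohr, W. von Wahl, Generic solvability of the equations of Navier--Stokes, Hiroshima Math. J. 17 (1987), 613--625.

\bibitem{Ta} G. I. Taylor, Dispersion of soluble matter in solvent flowing slowly through a tube, Proc. Roy. Soc. London Ser. A 219 (1953), 186--203.

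\bibitem{Yo} L. C. Young, Lectures on the calculus of variations and optimal control theory, W. B. Saunders, 1969.

\end{thebibliography}
\end{document}
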